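\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,cite}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ep}{\epsilon}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

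\begin{document}
\allowdisplaybreaks

\title[Multi-solitons of the 3-D Euler equations]{Multi-soliton solutions of the three-dimensional incompressible Euler equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct classical solutions of the incompressible Euler equations in $\R^3$ which exist for all large times and converge to a sum of $N$ travelling vortex rings. The rings are copies of one thin ring with smooth, compactly supported vorticity. Their sizes, axes and positions are arbitrary as long as their velocities are distinct, so the solutions have in general no symmetry. The convergence holds in $H^s$, for any prescribed $s$, at any rate below $t^{-2}$. The proof rests on resolvent estimates in a sector around the negative real axis, and does not require the rings to be stable.
\end{abstract}

\maketitle

\section{Introduction}

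This paper deals with the large time behaviour of the incompressible Euler equations
\begin{equation}\label{euler}
\left\{
\begin{array}{l}
\p_t\bu+\bu\cdot\na\bu+\na P=0,\\
\dv\bu=0,
\end{array}
\right.\qquad x\in\R^3,
\end{equation}
where $\bu$ is the velocity of the fluid and $P$ its pressure. A \emph{vortex ring} is a solution of the form $u(x-cte_3)$, where $u$ is axisymmetric, decays at infinity, and has its vorticity supported in a solid torus.

Vortex rings are the solitary waves of an ideal fluid. Their existence goes back to Fraenkel \cite{Fr} and Fraenkel and Berger \cite{FB}. Rings with swirl were obtained in \cite{Tu,CWZ}, and Abe \cite{Abe} constructed rings which are Beltrami flows in the moving frame. As for any solitary wave, one may ask whether there are \emph{multi-solitons}, that is, solutions which behave as $t\to\infty$ like several rings moving apart. For dispersive equations, constructing such solutions from $t=\infty$ is by now classical: see Martel \cite{Ma} for gKdV, C\^ote, Martel and Merle \cite{CMM} for unstable profiles, Martel and Merle \cite{MM} for profiles with algebraic tails, and Ming, Rousset and Tzvetkov \cite{MRT} for water waves.

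For the Euler equations, the closest result is due to D\'avila, del Pino, Musso and Parmeshwar \cite{DDMP}. They constructed a planar flow, with vorticity odd in both variables, which converges to two vortex pairs with opposite velocities. In three dimensions, the results we know on rings over long times assume axial symmetry without swirl, a class in which smooth solutions are always global. Guo, Jeong and Zhao \cite{GJZ} describe the motion of one concentrated ring for all times, and Sim \cite{Sim} proves the stability of two Hill vortices moving apart along their common axis. Leapfrogging rings were constructed on bounded time intervals by D\'avila, del Pino, Musso and Wei \cite{DDMW}, and as time-periodic solutions by Garc\'ia, Hassainia and Hmidi \cite{GHH}. If the axes of the rings differ, all symmetry is lost and global existence is itself in question; blow-up from smooth data has recently been reported, see \cite{ABC} and the references there. Global solutions without continuous symmetry include steady flows in bounded tori \cite{GLT}, and the solutions of \cite{EPT}, made of compactly supported steady flows \cite{Ga} which do not interact. To our knowledge, no classical solution converging to a sum of non-coaxial rings has been constructed.

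We shall use a family of vortex rings $u=u^\ep$ with radius one, thickness of order $\ep$ and speed $c>0$, for which $u\in H^\infty(\R^3)$ and $\omega=\curl u\in C_c^\infty(\R^3)$. It is described in Lemma \ref{ring}. For $\kappa_j,L_j>0$ and $R_j\in O(3)$, the field
\begin{equation}\label{copies}
u_j(x)=\kappa_jR_ju(R_j^{-1}x/L_j)\quad\text{travels with velocity}\quad c_j=\kappa_jcR_je_3 .
\end{equation}
Our main result reads as follows.

\begin{theorem}\label{main}
Let $s\geq3$ be an integer. There exists $\ep_s>0$ such that the following holds for almost every $\ep\in(0,\ep_s)$. Let $u_1,\dots,u_N$ be any copies \eqref{copies} of $u^\ep$ with pairwise distinct velocities $c_j$, let $x_1,\dots,x_N\in\R^3$, and let $b<2$. Then there exist $T>0$ and a solution
$$\bu\in C([T,\infty),H^s(\R^3))\cap C^1([T,\infty),H^{s-1}(\R^3))$$
of \eqref{euler} such that
\begin{equation}\label{conv}
\Big\|\bu(t)-\sum_{j=1}^Nu_j(\cdot-x_j-c_jt)\Big\|_{H^s(\R^3)}\lesssim t^{-b},\qquad t\geq T.
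\end{equation}
At each time, the support of $\curl\bu$ consists of $N$ disjoint solid tori.
\end{theorem}

\begin{remark}
If the $c_j$ span $\R^3$ and have different lengths, then $\bu(t)$ has no Euclidean symmetry. Indeed, by uniqueness a symmetry would persist for all times, so its linear part would fix every $c_j$. We do not claim that $\bu$ is $C^\infty$, since $\ep_s$ depends on $s$. Nor do we claim that it is stable, or that it is determined by \eqref{conv}.
\end{remark}

Let us describe the proof on a model. The velocity of a ring decays like $|x|^{-3}$, so each ring feels a strain of size $t^{-4}$, and its deformation $\zeta$ solves an equation of the type
\begin{equation}\label{toy}
\p_t\zeta+A\zeta=t^{-4}f+\mathcal N(\zeta).
\end{equation}
Rings are typically unstable in three dimensions, with infinitely many unstable directions \cite{WT,LH}. Thus one cannot count on an exponential dichotomy for $e^{-tA}$, and the source decays too slowly for Duhamel's formula from $t=\infty$.

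Instead, we look for $\zeta$ as a superposition of exponentials $e^{zt}$, with $z$ in a sector around the negative axis. Such superpositions form an algebra which contains $t^{-4}$. This device is borrowed from Borel--Laplace summation, see \cite{Co,CT}. It requires $(z+A)^{-1}$ only in the sector. For a Beltrami ring, the spectrum off the imaginary axis turns out to be discrete, and isolated eigenvalues are removed by Cauchy's formula.

The main difficulty is the limit $z\to0$, since $0$ lies in the continuous spectrum of $A$, which resonates there on a dense set of invariant tori. We prove a limiting absorption principle, whose limit is a version of the energy integral of ideal magnetohydrodynamics \cite{BFKK,Ne}. For each fixed azimuthal mode $n\geq2$, we show that this form is nondegenerate as $\ep\to0$; the computation recovers the classical factor $n^2(n^2-1)$ in the bending frequencies of a thin ring. Analytic continuation in $\ep$ then gives nondegeneracy for all these modes at once, for almost every $\ep$.

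The nonlinear problem is treated in Lagrangian variables, where no derivative is lost, as in \cite{EM}. As in \cite{MRT}, we first build an approximate solution of high order and then correct it.

Throughout, $\cP$ is the Leray projector on $\R^3$, and $(\cdot,\cdot)$, $\|\cdot\|$ are the scalar product and norm of $L^2$. We write $(r,\phi,x_3)$ for cylindrical coordinates. A field has \emph{mode} $n$ if its cylindrical components depend on $\phi$ through the factor $e^{\ii n\phi}$. It has \emph{degree} at most $\nu$ if it is a sum of modes $|n|\leq\nu$.

\textbf{Organisation of the paper.}
In Section 2 we state the resolvent estimates and deduce Theorem \ref{main} from them. They are proved in Section 3. The appendix contains the construction of the rings and some facts on the Biot--Savart law.

\section{Proof of Theorem \ref{main}}

The vorticity of our ring is supported in a smooth solid torus $K$. The relative velocity $U=u-ce_3$ is tangent to $\p K$, and
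\begin{equation}\label{beltrami}
\omega=\lambda U,\qquad U\cdot\na\lambda=0,\qquad\lambda\in C^\infty(\R^3),\quad\operatorname{supp}\lambda=K .
\end{equation}
For a vector field $\zeta$ on $K$ we set
$$\cL\zeta=U\cdot\na\zeta-\zeta\cdot\na U,\qquad\cK\zeta=\cP(\zeta\times\omega),\qquad A\zeta=\cL\zeta-\cK\zeta|_K .$$
Here $\cL$ generates the group of pull-backs by the flow of $U$, and norms of $\cK\zeta$ are taken on $\R^3$. Let $H^d_{\dv}$ be the space of divergence free fields in $H^d(K)$, with no boundary condition. By \eqref{beltrami},
\begin{equation}\label{curl}
\curl\cK\zeta=\lambda\cL\zeta-(\zeta\cdot\na\lambda)U\qquad\text{if }\dv\zeta=0 .
\end{equation}
We put $\bS=\{z\neq0:|\arg(-z)|\leq\pi/6\}$ and $[z]=\min(1,|z|)$. The next result is proved in Section 3.

\begin{theorem}\label{resolvent}
Let $n_0\geq1$. For almost every sufficiently small $\ep$ the following holds.

\emph{(i)} The norm of $e^{t\cL}$ on $H^d(K)$ is $O((1+|t|)^{d+1})$, for every integer $d\geq0$.

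\emph{(ii)} There are a finite set $\Sigma\subset\bS$ and bounded operators $f\mapsto(\zeta,p)$ from $H^0_{\dv}$ to $H^0_{\dv}\times\C^3$, continuous in $z\in\bS\setminus\Sigma$ and preserving modes, such that $(z+A)\zeta+zp=f$ and
$$[z]^2(\|\zeta\|+|p|)+[z](\|\cK\zeta\|+|zp|)\lesssim\|f\| .$$

\emph{(iii)} If $f$ has degree at most $n_0$, then for all $d\geq0$ and $\delta>0$,
$$[z]^{2+\delta}\|\zeta\|_{H^d}+[z]^{1+\delta}\|\cK\zeta\|_{H^d}\lesssim\|f\|_{H^d}.$$
The estimates are uniform for $z\in\bS$ outside any neighbourhood of $\Sigma$.
\end{theorem}

In the rest of this section, $K$ is the disjoint union of the supports $K_j$ of $\omega_j=\curl u_j$. The symbols $U,\omega,\cL,\cK$, the constant vectors $p$ and the notion of degree are understood ring by ring. By scaling, Theorem \ref{resolvent} still holds, with a larger finite set $\Sigma$. We decrease the opening of $\bS$ so that no point of $\Sigma$ lies on its boundary. We may assume that $7/4\leq b<2$.

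\medskip
\noindent\textbf{Lagrangian formulation.}
For a map $X:K\to\R^3$, let $\bu[X]=\sum_l\bu_l$, where
$$\bu_l(x')=\frac1{4\pi}\int_{K_l}\frac{(\omega\cdot\na X)(x)\times(x'-X(x))}{|x'-X(x)|^3}\dd x .$$
If $X$ is an embedding with Jacobian $J=\det\na X>0$, then $\bu[X]$ is divergence free, and its curl is the push-forward $(J^{-1}\omega\cdot\na X)\circ X^{-1}$ of $\omega$ as a two-form. We shall solve
\begin{equation}\label{lag}
\cR(X):=(\p_t+U\cdot\na)X-\bu[X]\circ X=0\quad\text{on }K,
\end{equation}
with $X$ close to the map $X^0$ given by $X^0=x+x_j+c_jt$ on $K_j$. The following lemma is proved in the appendix.

\begin{lemma}\label{structure}
Let $d\geq3$ and $X=X^0+\eta$, with $1/t$ and $\|\eta\|_{H^d}$ small.

\emph{(a)} We have $\bu[X]\circ X=\mathcal B(\eta)+t^{-3}\mathcal M(1/t,\eta)$, where $\mathcal B$ and $\mathcal M$ are analytic near the origin with values in $H^d(K)$. The map $\mathcal B$ acts on each ring separately, commutes with the rotations about its axis, and satisfies $\mathcal B(\eta+p)=\mathcal B(\eta)$. On $K_j$, the coefficient of $t^{-i}$ in $\mathcal M$ is a polynomial of degree at most $i$ in $x+\eta(x)$, whose coefficients are analytic functionals of $\eta$.

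\emph{(b)} For a field $\zeta(t,x)$ and constant vectors $p(t)$,
\begin{equation}\label{linearization}
\begin{aligned}
\cR'(X)[\zeta\cdot\na X+p]={}&\zeta\cdot\na\cR(X)+\na X\,(\p_t+\cL)\zeta\\
&+J^{-1}\na X\big(\dot p-\cK\zeta+\Lambda_X(\zeta,p)\big),
\end{aligned}
\end{equation}
where $\Lambda_X(\zeta,p)=\Lambda^1\cK\zeta+\Lambda^2\dot p+t^{-3}\Lambda^3(\zeta,p)$. For $0\leq d'\leq d-3$, the $\Lambda^i$ are bounded operators with values in $H^{d'}_{\dv}$, when $\cK\zeta$ is measured in $H^{d'}$ and $\zeta$ in $L^2$. They depend analytically on $(1/t,\eta)$, and $\Lambda^1,\Lambda^2$ vanish at $\eta=0$.
\end{lemma}

\noindent\textbf{An algebra of Laplace transforms.}
For a Banach space $H$ and $a\geq0$, let $\cA^a_T(H)$ be the space of functions
$$f(t)=\int_\bS e^{z(t-T)}\hat f(z)\dd\mathsf m(z),\qquad t\geq T,$$
where $\mathsf m$ is a finite positive measure and $[z]^{-a}\hat f$ is Bochner integrable. The norm is the infimum of $\int[z]^{-a}\|\hat f\|_H\dd\mathsf m$ over all representations. This is a Banach space, stable under complex conjugation. We use four properties.

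\begin{itemize}
\item We have $\|f(t)\|_H\lesssim(1+t-T)^{-a}\|f\|_{\cA^a_T}$, and $\p_t$ maps $\cA^a_T$ to $\cA^a_{T+1}$.
\item For fixed $f$, the norm $\|f\|_{\cA^a_T}$ tends to $0$ as $T\to\infty$, by dominated convergence.
\item Since $|z+z'|\geq\max(|z|,|z'|)$ on $\bS$, a bounded bilinear map sends $\cA^a_T\times\cA^{a'}_T$ to $\cA^{a+a'}_T$, with no larger norm. Hence small elements of $\cA^0_T$ can be substituted in analytic maps.
\item We have $t^{-i}\in\cA^a_T$ for $a<i$, because $t^{-i}$ is a multiple of $\int_0^\infty e^{-\tau t}\tau^{i-1}\dd\tau$.
\end{itemize}

\begin{corollary}\label{cor}
The following statements hold, with bounds independent of $T$.

\emph{(i)} If $f\in\cA^a_T(H^d)$ and $a\geq d+2$, then $(\p_t+\cL)\zeta=f$ has a solution with $\zeta,\cL\zeta\in\cA^{a-d-2}_T(H^d)$. At most one solution is $o(1/t)$ in $L^2$.

\emph{(ii)} If $f\in\cA^a_T(H^0_{\dv})$ and $a\geq3$, then $(\p_t+A)\zeta+\dot p=f$ has a divergence free solution with $(\zeta,p)\in\cA^{a-2}_T(L^2)$ and $(\cK\zeta,\dot p)\in\cA^{a-1}_T(L^2)$.

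\emph{(iii)} If in addition $f\in\cA^a_T(H^d)$ has degree at most $\nu\leq n_0$, and $0<\delta<1$, then $\zeta$ can be chosen of degree at most $\nu$, with $(\zeta,p)\in\cA^{a-2-\delta}_T(H^d)$ and $(\cK\zeta,\dot p)\in\cA^{a-1-\delta}_T(H^d)$.

If $f$ is real, the solutions can be chosen real.
\end{corollary}

\begin{proof}
By Theorem \ref{resolvent}(i), the operators $(z+\cL)^{-1}$ and $\cL(z+\cL)^{-1}$ are $O([z]^{-d-2})$ on $H^d$, and we apply them to $\hat f$. Uniqueness follows from $\|\zeta_0\|\lesssim(1+t)\|e^{-t\cL}\zeta_0\|$.

For (ii) and (iii), we may assume, after an orthogonal projection, that $\hat f$ is divergence free and has the same degree as $f$. Take disjoint discs of radius $2r_0$ in $\bS$, centred at the points $z_*\in\Sigma\cap\bS$. For $|z-z_*|<r_0$ we have
$$e^{z(t-T)}=\frac1{2\pi\ii}\oint_{|z'-z_*|=2r_0}\frac{e^{z'(t-T)}}{z'-z}\dd z' .$$
Thus, at the cost of a constant independent of $T$, the measure representing $f$ can be taken to vanish within distance $r_0$ of $\Sigma$. We then apply the operators of Theorem \ref{resolvent} to $\hat f$. For real $f$ we take real parts.
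\end{proof}

\noindent\textbf{An approximate solution.}

\begin{lemma}\label{approx}
For every integer $M\geq4$ there is an integer $n_0$, depending only on $M$, with the following property. If the ring satisfies Theorem \ref{resolvent} with this $n_0$, then for every $d\geq3$ there are $T$ and a real map $X$ such that
$$X-X^0\in\cA^b_T(H^d),\qquad J-1\in\cA^M_T(H^d),\qquad\cR(X)\in\cA^M_T(H^d).$$
\end{lemma}

\begin{proof}
We argue by a finite induction. Each step uses finitely many derivatives and may increase $T$. We therefore start from a sufficiently large Sobolev index, and omit both from the notation. The sign $\equiv$ means equality modulo $\cA^M$. Put $\delta=(2-b)/2\leq1/8$. The induction hypothesis, for $4-\delta\leq a\leq M$, is
\begin{equation}\label{induction}
X-X^0\in\cA^b\text{ has degree at most }\nu,\qquad J\equiv1,\qquad E:=(\na X)^{-1}\cR(X)\in\cA^a .
\end{equation}
By Lemma \ref{structure}(a), $\mathcal M(0,0)$ is constant on each ring. For $X=X^0-\frac12t^{-2}\mathcal M(0,0)$, the residual is an analytic function of $1/t$ which is $O(t^{-4})$. This gives \eqref{induction} with $a=4-\delta$ and $\nu=1$.

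Assume \eqref{induction}. Expand $E$ to order $M$ in $1/t$ and $X-X^0$. Multilinear maps commuting with rotations add degrees. So Lemma \ref{structure}(a) shows that $E\equiv E'$, where $E'$ has degree at most some $\nu'$ depending only on $\nu$ and $M$. Piola's identity gives $\dv(JE)=(\p_t+U\cdot\na)J$, so $\dv E'\equiv0$. Set $f=E'-\na\Delta^{-1}\dv E'$, with the Dirichlet Laplacian of $K$. Then $f\equiv E$ is divergence free and has degree at most $\nu'$. If $\nu'\leq n_0$, Corollary \ref{cor}(iii) gives a real divergence free solution of
$$(\p_t+A)\zeta+\dot p=-f,\qquad(\zeta,p)\in\cA^{a-2-\delta}\subset\cA^b,\qquad(\cK\zeta,\dot p)\in\cA^{a-1-\delta}.$$
For $0\leq\sigma\leq1$ define
$$X_\sigma=\sum_{i=0}^M\frac{\sigma^i}{i!}(\zeta\cdot\na)^iX+\sigma p,$$
and let $J_\sigma,E_\sigma$ be the corresponding Jacobian and residual. Then $X_\sigma-X^0\in\cA^b$ and $\p_\sigma X_\sigma\equiv\zeta\cdot\na X_\sigma+p$. Since $\dv\zeta=0$, we get $\p_\sigma J_\sigma\equiv\zeta\cdot\na J_\sigma$. We integrate this relation in $\sigma$ and iterate it $M$ times. Each iteration gains a factor in $\cA^b$, so $J_\sigma\equiv1$. Now \eqref{linearization} becomes
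$$\p_\sigma E_\sigma\equiv\zeta\cdot\na E_\sigma-E_\sigma\cdot\na\zeta-E+\Lambda_{X_\sigma}(\zeta,p).$$
The last term is in $\cA^{a+1/2}$, because $\Lambda^1,\Lambda^2\in\cA^b$ and $t^{-3}\in\cA^{3-\delta}$. The same iteration gives $E_\sigma\in\cA^a$, uniformly in $\sigma$. Integrating once more, we find $E_1\in\cA^{\min(M,a+1/2)}$.

Thus $X_1$ satisfies \eqref{induction} with $a$ replaced by $\min(M,a+1/2)$, and with a degree bounded in terms of $\nu$ and $M$. At most $2M$ steps are needed. We take for $n_0$ the largest degree which can occur in them.
\end{proof}

\noindent\textbf{The linearized equation.}
Fix $M_0=(s+3)^2$ and $M=2M_0$. Take $n_0$ from Lemma \ref{approx}, and $\ep$ as in Theorem \ref{resolvent}. Let $X$ be the approximate solution with $d=s+3$, and set
$$\mathbf L(\zeta,p)=(\p_t+A)\zeta+\dot p+\Lambda_X(\zeta,p).$$

\begin{lemma}\label{linear}
For all large $T$ and all real $f\in\cA^M_T(H^s)$, the equation $\mathbf L(\zeta,p)=f$ has a real solution with
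$\|(\zeta,p,\dot p)\|_{\cA^{M_0}_T(H^s)}\leq C\|f\|_{\cA^M_T(H^s)}$, where $C$ does not depend on $T$.
\end{lemma}

\begin{proof}
First solve $(\p_t+\cL)\zeta_0=f$ by Corollary \ref{cor}(i). The remaining source $\cK\zeta_0-\Lambda_X(\zeta_0,0)$ is divergence free. So we may assume that $f\in\cA^a_T(H^s_{\dv})$ with $a=M-s-2$.

The norms of $\Lambda^1,\Lambda^2$ in $\cA^1_T$ and of $t^{-3}\Lambda^3$ in $\cA^2_T$ tend to $0$ as $T\to\infty$. Hence the pair given by Corollary \ref{cor}(ii) solves $\mathbf L(\zeta,p)=f$ up to an error whose norm in $\cA^a_T(H^0_{\dv})$ is at most half that of $f$. Repeating and summing, we obtain an exact divergence free solution with the bounds of Corollary \ref{cor}(ii).

It remains to prove regularity. Put
$$v=(\p_t+\cL)\zeta=f+\cK\zeta-\dot p-\Lambda_X(\zeta,p)\in\cA^{a-1}_T(L^2).$$
Suppose that $v\in\cA^{a'}_T(H^d)$ with $a'>d+3$. By Corollary \ref{cor}(i), including uniqueness, $\zeta$ and $\cL\zeta$ are in $\cA^{a'-d-2}_T(H^d)$. By \eqref{curl}, $\cK\zeta\in\cA^{a'-d-2}_T(H^{d+1})$. If $d<s$, the same then holds for $v$. We apply this for $d=0,\dots,s$. The total loss in the exponent is $s+3+\sum_{d=0}^s(d+2)\leq M_0$.
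\end{proof}

\noindent\textbf{Conclusion for Theorem \ref{main}.}
We look for a solution $\tilde X=X+h$ of \eqref{lag}, with $h=\zeta\cdot\na X+p$. Write $\cR(X+h)=\cR(X)+\cR'(X)h+\mathcal N(h)$. The transport part of $\cR$ is linear, so Lemma \ref{structure}(a) gives, for small $h,h'$,
$$\|\mathcal N(h)-\mathcal N(h')\|_{\cA^M_T(H^s)}\lesssim\|(h,h')\|_{\cA^{M_0}_T(H^s)}\|h-h'\|_{\cA^{M_0}_T(H^s)} .$$
By \eqref{linearization}, the equation is $\mathbf L(\zeta,p)=\mathbf N(\zeta,p)$, where
\begin{align*}
\mathbf N(\zeta,p)={}&-(\na X)^{-1}\big(\cR(X)+\zeta\cdot\na\cR(X)+\mathcal N(h)\big)\\
&+(1-J^{-1})\big(\dot p-\cK\zeta+\Lambda_X(\zeta,p)\big).
\end{align*}
In the norms of Lemma \ref{linear}, $\mathbf N(0)$ tends to $0$ as $T\to\infty$. Moreover, the Lipschitz constant of $\mathbf N$ on a small fixed ball is at most $1/(2C)$ for large $T$. Starting from $Z_0=0$, we use Lemma \ref{linear} to solve $\mathbf LZ_1=\mathbf N(0)$ and
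$$\mathbf L(Z_{i+1}-Z_i)=\mathbf N(Z_i)-\mathbf N(Z_{i-1}),\qquad i\geq1 .$$
The increments decrease geometrically. The limit gives a real solution of \eqref{lag} with $\|\tilde X-X^0\|_{H^s}\lesssim t^{-b}$.

For large $T$, the map $\tilde X(t)$ is an embedding. Let $\bu=\bu[\tilde X]$. Equation \eqref{lag} says that $\tilde X$ sends the trajectories of $U$ to trajectories of $\bu$. The flow of $U$ preserves $\omega$, and $\curl\bu$ is the push-forward of $\omega$ by $\tilde X$. Hence $\curl\bu$ is transported as a two-form by the flow of $\bu$, which is the vorticity form of \eqref{euler}. Finally, since $\omega_j$ is smooth, $\curl\bu_j$ differs from $\omega_j(\cdot-x_j-c_jt)$ by $O(t^{-b})$ in $H^{s-1}$, on a set of bounded measure. The Biot--Savart law gives \eqref{conv}. \qed

\section{Resolvent estimates for thin Beltrami rings}

We first describe the rings. Let $F$ vanish on $(-\infty,0]$, and let $F''$ be the multiple of $\mathbf 1_{(0,1)}(\tau)e^{-1/(\tau(1-\tau))}$ with integral one. Then $F'=1$ on $[1,\infty)$. Primitives of log-concave functions are log-concave, so $FF''\leq F'^2$. Moreover,
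\begin{equation}\label{F}
F'\sim\tau^2F'',\quad F\sim\tau^4F''\ \ (\tau\to0^+),\qquad|F^{(i)}|\lesssim_{i,\delta}F^{1-\delta}\ \text{on }[0,2]
\end{equation}
for all $i\geq0$ and $0<\delta<1$. Put $G=FF'$, and let $\Psi(\rho)$ be the regular solution of
$$\Psi''+\Psi'/\rho+G(\Psi)=0,\qquad\Psi(0)=2.$$
We have $\Psi'<0$ for $\rho>0$, and $\Psi$ vanishes at a single point $\rho_0$. Let $\Gamma=\int_{\R^2}G(\Psi(|y|))\dd y$ and $\ell=\log(1/\ep)$. Near the circle $\mathcal C=\{r=1,x_3=0\}$ we use the variable $y=(r-1,x_3)/\ep$, with $\rho=|y|$ and clockwise polar angle $\alpha$. Let $D=\{\rho\leq\rho_0+1\}$.

\begin{lemma}\label{ring}
For $0<\ep<\ep_0$ there is a vortex ring satisfying \eqref{beltrami} with the following properties.

\emph{(a)} For $y\in D$,
$$U=\na\psi\times\na\phi+\ep^{-1}F(\psi)\na\phi,\qquad\lambda=\ep^{-1}F'(\psi),$$
and $K=\{y\in D:\psi\geq0\}$. The function $\psi$ attains its maximum $2$ at $y=0$, and tends to $\Psi$ in $C^\infty$ near $\{\rho\leq\rho_0\}$ as $\ep\to0$. Moreover $c=\Gamma\ell/4\pi+O(1)$, $|u|\lesssim(\ep+\operatorname{dist}(x,\mathcal C))^{-1}$, and in the sense of distributions
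\begin{equation}\label{concentration}
\omega\to\Gamma e_\phi\,\delta_{\mathcal C},\qquad\ell^{-1}u\otimes u\to\frac{\Gamma^2}{4\pi}(\mathrm{Id}-e_\phi\otimes e_\phi)\,\delta_{\mathcal C}.
\end{equation}

\emph{(b)} There is an embedding $Y\in C^5(D,\R^2)$ such that $\psi\circ Y=\Psi$ where $\Psi\leq1$, and $\psi\circ Y>1$ elsewhere. Both $Y$ and $\na_y^2\psi(0)$ are the values at $\mu=\ep\ell$ of analytic functions of $(\ep,\mu)$ near $(0,0)$, and $Y=\mathrm{id}$ at $(0,0)$.

\emph{(c)} On $K\setminus\mathcal C$ there are coordinates $(I,\theta_1,\theta_2)\in(0,I_K]\times\mathbb T^2$, with volume form $\mathrm dI\wedge\mathrm d\theta_1\wedge\mathrm d\theta_2$, such that
$$U=\Omega_1(I)\p_{\theta_1}+\Omega_2(I)\p_{\theta_2},\qquad\p_{\theta_2}=\p_\phi .$$
The translations in $\theta$ form a smooth action on $K$. The functions $I$, $\Omega_1>0$ and $\Omega_2$ are smooth in $\psi\in[0,2]$, and $\mathrm dI/\mathrm d\psi<0$. The ratio $q=\Omega_2/\Omega_1$ satisfies
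\begin{equation}\label{q}
q=\frac{\ep F(\psi)}{2\pi}\oint\frac{|\mathrm dy|}{r|\na_y\psi|}\approx\ep F(\psi),\qquad q\leq\frac12,\qquad\sup_I\frac{\mathrm d}{\mathrm dI}\log q<0,
\end{equation}
the integral being taken on the level curve of $\psi$. Also $\theta_2-\phi=O(F(\psi))$. As $\ep\to0$, the triple $(\ep^{-2}I,\theta_1,\ep^{-1}(\theta_2-\phi))$ tends to $(\rho^2/2,\alpha,0)$ in $C^1$ away from $y=0$. Uniformly in $\ep$, the $y$-gradients of its entries are $O(\rho)$, $O(1/\rho)$, $O(1)$, and $I\approx\ep^2\rho^2$.
\end{lemma}

The proof is in the appendix. By (c), the flow of $U$ is the translation of $\theta$ by $t\Omega(I)$, where $\Omega=(\Omega_1,\Omega_2)$. Its derivatives of order $i$ are thus $O((1+|t|)^i)$, and Theorem \ref{resolvent}(i) follows.

\medskip
\noindent\textbf{Reduction to a sesquilinear form.}
Let $\cH_n$ be the space of divergence free fields of mode $n$ in $L^2(\R^3)$. By complex conjugation it suffices to treat $n\geq0$. For $z\in\bS$ and $v,w\in\cH_n$, set
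$$\fh_z(v,w)=(v,w)-(\cK\zeta,w),\qquad\zeta=(z+\cL)^{-1}v|_K .$$
For $k=(m,n)$, let $v^I_m,v^1_m,v^2_m$ be the coefficients of $v\cdot\na I$, $v\cdot\na\theta_1$, $v\cdot\na\theta_2$ on $e^{\ii k\cdot\theta}/2\pi$. We often drop the index $m$, and primes on functions of $I$ denote $\mathrm d/\mathrm dI$. We have
\begin{equation}\label{div}
(v^I)'+\ii mv^1+\ii nv^2=0,
\end{equation}
and $\sum_m|v|_m^2\lesssim\|v\|^2$, where $|v|_m^2=\int(I^{-1}|v^I|^2+I|v^1|^2+|v^2|^2)\dd I$. Hence, as a function of $\log I$,
\begin{equation}\label{H1}
\|v^I\|_{L^2}\leq|v|_m,\qquad\|v^I\|_{H^1}\lesssim(1+|k|)|v|_m .
\end{equation}
In particular $v^I$ vanishes at $I=0$, and it vanishes identically if $k=0$. With $\gamma=z+\ii k\cdot\Omega$, we have $|\gamma|\gtrsim|z|+|m+nq|$ and
\begin{equation}\label{zeta}
\zeta^I=\frac{v^I}\gamma,\qquad\zeta^i=\frac{v^i}\gamma+\frac{\Omega_i'v^I}{\gamma^2},\quad i=1,2 .
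\end{equation}
Computing the triple product $\lambda\det(\zeta,U,\bar w)$ in these coordinates, we get $(\cK\zeta,w)=\sum_m\ft^m_z$, where
$$\ft^m_z=\int\lambda\big[\zeta^I(\Omega_1\bar w^2-\Omega_2\bar w^1)-\bar w^I(\Omega_1\zeta^2-\Omega_2\zeta^1)\big]\dd I .$$
This is zero if $k=0$. If $n\neq0$, we eliminate $\zeta^2,w^2$ by \eqref{div}. The bracket becomes $n^{-1}[-\ii\Omega_1(\zeta^I\bar w^I)'+k\cdot\Omega\,(\zeta^1\bar w^I-\zeta^I\bar w^1)]$. Integrating by parts, and using \eqref{zeta} and $\ii k\cdot\Omega=\gamma-z$, we find
\begin{equation}\label{tn}
\ft^m_z=\frac\ii n\int\Big[\Big(\frac{\lambda'\Omega_1}\gamma+\frac{z\lambda\Omega_1'}{\gamma^2}\Big)v^I\bar w^I-\lambda\Big(1-\frac z\gamma\Big)(v^1\bar w^I-v^I\bar w^1)\Big]\dd I .
\end{equation}
If $m\neq0$, eliminating $\zeta^1,w^1$ gives in the same way
\begin{equation}\label{tm}
\ft^m_z=-\frac\ii m\int\Big[\Big(\frac{\lambda'\Omega_2}\gamma+\frac{z\lambda\Omega_2'}{\gamma^2}\Big)v^I\bar w^I-\lambda\Big(1-\frac z\gamma\Big)(v^2\bar w^I-v^I\bar w^2)\Big]\dd I .
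\end{equation}
We define $\ft^m_0$ by deleting the terms with a factor $z$ and replacing $\gamma$ by $\ii\Omega_1(m+nq+\ii0)$. The two formulas still agree, since they differ by $(mn)^{-1}\int(\lambda v^I\bar w^I)'\dd I=0$.

Because $\Omega_2$ vanishes on $\p K$, the first term of $\ft^0_z$ is not bounded as $z\to0$, and we set it apart. For $z\in\bS\cup\{0\}$ we write
\begin{equation}\label{split}
\fh_z(v,w)=(v,w)+\int W_zv^I_0\bar w^I_0\dd I-\fk_z(v,w),\qquad W_z=\frac{|\lambda'|\Omega_1}{n^2(\Omega_2-\ii z/n)},
\end{equation}
where $\fk_z$ collects all the other terms, and $W_z=0$ if $n=0$. Put
$$\|v\|_z^2=\|v\|^2+\int|W_z||v_0^I|^2\dd I .$$
The form $\fh_0$ is defined on the Hilbert space $\cV_n=\{v\in\cH_n:\|v\|_0<\infty\}$. We have $|W_z|\lesssim W_0$ and $-2\pi/3\leq\arg W_z\leq0$. Multiplying \eqref{split} by $e^{\ii\pi/3}$ and taking real parts, we obtain
\begin{equation}\label{sectorial}
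\tfrac12\|v\|_z^2\leq|\fh_z(v,v)|+|\fk_z(v,v)| .
\end{equation}

\begin{lemma}\label{lap}
Fix $\ep\in(0,\ep_0)$.

\emph{(a)} For $z\in\bS$ with $|z|\leq1$, we have $|\fk_z(v,w)|\leq\delta_n\|v\|_z\|w\|_z$, where $\delta_n\to0$ as $n\to\infty$.

\emph{(b)} The form $\fk_0$ is compact on $\cH_n$.

\emph{(c)} If $q|_{I=0}$ is irrational and $n$ is fixed, then $|(\fk_z-\fk_0)(v,w)|\leq o(1)\|v\|_z\|w\|_z$ as $z\to0$ in $\bS$.
\end{lemma}

\begin{proof}
\emph{The term $m=0$, $n\geq1$.} By \eqref{F}, $\lambda\leq\delta|\lambda'|$ in a collar of $\p K$, and outside this collar $|\gamma|\gtrsim_\delta n$. Hence
$$n^{-1}|z\lambda\Omega_1'\gamma^{-2}|\leq C\delta|W_z|+C_\delta|z|n^{-3}.$$
The last term of \eqref{tn} is $O(n^{-1})|v|_0|w|_0$, and $\lambda z/\gamma\to0$ uniformly as $z\to0$. By \eqref{div}, $|v^I|\leq n\sqrt I\,|v|_0$. So $v\mapsto v^I/\sqrt I\in L^2(\mathrm dI)$ is compact, by dominated convergence. This proves (a)--(c) for this term.

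\emph{Uniform bounds for $m\neq0$.} If $|m|>n$, then $|\gamma|\gtrsim|m|$, and \eqref{tm} gives $|\ft_z^m|\lesssim|m|^{-1}|v|_m|w|_m$. Let now $0<|m|\leq n$. We claim that
\begin{equation}\label{claim}
|\ft^m_z|\lesssim n^{-1/4}|v|_m|w|_m .
\end{equation}
The last term of \eqref{tn} is $O(n^{-1})|v|_m|w|_m$. So is the contribution of any region where $|m+nq|\gtrsim I$. By \eqref{q}, this lower bound holds everywhere unless $m+nq$ has a zero $I_*>0$, and in that case $|m+nq|\gtrsim|I-I_*|$.

Put $\tau=k\cdot\Omega=\Omega_1(m+nq)$ and $x=\tau/(\delta_0I_*)$, where $\delta_0$ is a small constant independent of $k$. If $|x|\geq1/2$, then $|m+nq|\gtrsim I$. We may therefore insert in the integral a cut-off $\chi(x)$, supported in $|x|<1$ and equal to one for $|x|\leq1/2$. Where $|x|\leq1$ we have $I\approx I_*$, $nq\geq1/2$ and
$$|\tau'|=|n\Omega_1q'+\Omega_1'(m+nq)|\gtrsim nq .$$
Taking $x$ as variable and putting $z'=z/(\delta_0I_*)$, we are left with
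\begin{equation}\label{plemelj}
\frac\ii n\int\Big(\frac{g_1(x)}{z'+\ii x}+\frac{z'g_2(x)}{(z'+\ii x)^2}\Big)\dd x,\qquad(g_1,g_2)=\chi\,\frac{(\lambda'\Omega_1,\lambda\Omega_1')}{|\tau'|}\,v^I\bar w^I .
\end{equation}
By \eqref{F}, $\lambda$, $q$ and their first two derivatives are $O(q^{7/8})=O(n^{1/8}q)$ in this region. So the factor in front of $v^I\bar w^I$ is $O(n^{-3/4})$ in $C^1$. By \eqref{H1}, $v^I\bar w^I$ is $O(n^{3/2})|v|_m|w|_m$ in $C^{1/2}$. The integral in \eqref{plemelj} is bounded, uniformly in $z'\in\bS$, by any H\"older norm of $(g_1,g_2)$: subtract the values at $x=0$ and use $|z'+\ii x|\gtrsim|z'|+|x|$. This proves \eqref{claim}, and (a) follows.

\emph{Fixed $k$ with $m\neq0$.} By the bound for $|m|>n$, it suffices to prove (b) and (c) for each $m$. We use \eqref{tm}. By \eqref{H1}, the map $v\mapsto v^I$ is compact into $L^2(\mathrm dI)$. It is also compact into $C^{1/4}$ near the support of $\lambda'$, which avoids $I=0$. This gives (b). Under the assumption of (c), $m+nq$ does not vanish at $I=0$. Its only possible zero is thus a simple interior one, near which we get an integral like \eqref{plemelj}. As $z'\to0$, its first part tends to the boundary value defining $\ft_0^m$, and its second part tends to $0$, uniformly for $g_1,g_2$ bounded in $C^{1/2}$. Finally, $z/\gamma\to0$ in $L^2(\mathrm dI)$, while $v^I,w^I$ are bounded in $L^\infty$. This gives (c).
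\end{proof}

\noindent\textbf{The thin limit of a fixed mode.}
We now fix $n\geq0$ and let $\ep\to0$; in this part, constants do not depend on $\ep$. For small $\ep$ we have $nq\leq1/2$, so $\fh_0$ is Hermitian.

Let $\xi$ be the curl of a smooth field of mode $n$, independent of $\ep$. Near $\mathcal C$ we can choose the potential $\mathsf a$ so that it vanishes on $\mathcal C$. To do so, subtract the gradient of $e^{\ii n\phi}$ times an affine function of $(r,x_3)$, and a multiple of $\na\phi$ if $n=0$. We define
$$B\xi=\curl(\chi(y)\mathsf a)\in\cH_n,\qquad l_\xi(v)=\ep^{-1}(v,B\xi),$$
where $\chi\in C_c^\infty(\R^2)$ equals one on $D$. Then $B\xi=\xi$ on $K$, $B\xi$ is uniformly bounded, and $\|B\xi\|\lesssim\ep$.

\begin{lemma}\label{coercive}
Suppose that the $(e_r,e_3)$-components of two such fields $\xi_1,\xi_2$ are linearly independent on $\mathcal C$. Then for small $\ep$ and all $v\in\cV_n$,
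$$\fh_0(v,v)\geq C^{-1}\|v\|^2-C|l_{\xi_1}(v)|^2-C|l_{\xi_2}(v)|^2 .$$
\end{lemma}

\begin{proof}
Write the cylindrical components of $v$ as $\ep^{-1}e^{\ii n\phi}V(y)$, so that $\|v\|^2=2\pi\int|V|^2r\dd y$. For $m\neq0$, formula \eqref{tm} reads
\begin{equation}\label{thinm}
-\ft^m_0(v,v)=\int\frac{\lambda'q\,|v^I|^2}{m(m+nq)}\dd I-\frac\ii m\int\lambda(v^2\bar v^I-v^I\bar v^2)\dd I .
\end{equation}
For $m=0$ and $n\geq1$ we have $v^I=-\ii n\Phi$, with $\Phi=\int_0^Iv^2\dd I$, and \eqref{tn} reads
\begin{equation}\label{thin0}
-\ft^0_0(v,v)=\int\frac{|\lambda'|}q|\Phi|^2\dd I-2\operatorname{Re}\int\lambda v^1\bar\Phi\dd I .
\end{equation}
We pass to the variables $\ep^{-2}I$, $\ep\lambda$, $q/\ep$, $v^I$, $\ep^2v^1$, $\ep v^2$, $\Phi/\ep$. The only change in \eqref{div}, \eqref{thinm} and \eqref{thin0} is that $n$ becomes $n\ep$. By Lemma \ref{ring}(c), $\fk_0$ is therefore bounded uniformly in $\ep$, and its terms with $m\neq0$ are $O(1/|m|)$.

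If the lemma fails, there is then a sequence $\ep\to0$, with $\|v\|=1$, such that $l_{\xi_i}(v)\to0$ and $\limsup\fh_0(v,v)\leq0$. Along a subsequence, the fields $V$ converge weakly in $L^2_{\rm loc}$ to a field in $L^2(\R^2)$, again called $V$, whose planar part is divergence free. Let $V_\rho,V_\alpha,V_\phi$ be the coefficients of its polar components on $e^{\ii m\alpha}/2\pi$. The rescaled $(v^I,v^1,v^2)$ tend weakly to $(\rho V_\rho,V_\alpha/\rho,V_\phi)$, and $q/\ep\to\rho F/|\Psi'|$. Here and below, $F$, $G$ and their derivatives are evaluated at $\Psi$. By \eqref{div}, the rescaled $v^I$ and $\Phi/\sqrt I$ converge strongly in $L^2$. Hence $\fk_0(v,v)$ passes to the limit. The two other terms of \eqref{split} are lower semicontinuous.

We conclude that $\sum_m\fh^m(V)\leq0$, with the following limit forms. For $m\neq0$, write $\rho V_\rho=\ii m\varphi$ and $V_\alpha=-\p_\rho\varphi$. Then
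$$\fh^m=\int_0^\infty\Big(|\p_\rho\varphi|^2+\Big(\frac{m^2}{\rho^2}-G'\Big)|\varphi|^2+|V_\phi-F'\varphi|^2\Big)\rho\dd\rho .$$
For $m=0$ we have $V_\rho=0$. If $n\geq1$, then with $\Phi=\int_0^\rho V_\phi\,\rho\dd\rho$,
$$\fh^0=\int_0^\infty\Big(\Big|V_\alpha-\frac{F'\Phi}\rho\Big|^2+|V_\phi|^2\Big)\rho\dd\rho+\int_0^{\rho_0}\Big(\frac{F''\Psi'^2}F-F'^2\Big)|\Phi|^2\frac{\mathrm d\rho}\rho .$$
If $n=0$, then $\fh^0=\int(|V_\alpha|^2+|V_\phi|^2)\rho\dd\rho$.

By Lemma \ref{column}, all these forms are nonnegative. They vanish only if $V$ contains just the frequencies $m=\pm1$, with $\varphi\in\C\Psi'$ and $V_\phi=F'\varphi$. This means that $V=e\cdot\na_yU^*$, where $e$ is a constant planar vector and $U^*=-\Psi'e_\alpha+Fe_\phi$ is the limiting column.

In the variable $y$, the field $e^{-\ii n\phi}B\xi_i$ converges uniformly to a compactly supported divergence free field. On $D$ this limit equals the constant value $\xi_i^*$ of $e^{-\ii n\phi}\xi_i$ on $\mathcal C$. Since $e\cdot\na U^*$ differs from $-e\times\curl U^*$ by a gradient,
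$$0=\lim l_{\xi_i}(v)=-2\pi\Gamma\,(e\times e_\phi)\cdot\overline{\xi_i^*},\qquad i=1,2 .$$
Thus $e=0$ and $V=0$. Then $\fk_0(v,v)\to0$, so $\liminf\fh_0(v,v)\geq1$, a contradiction.
\end{proof}

From now on $e$ denotes the constant vector of mode $n$, namely $e_3$ if $n=0$ and $e_1+\ii e_2$ if $n=1$. Note that $\cL e=\cK e=-e\cdot\na u$.

\begin{lemma}\label{thin}
Fix $n$, and let $\ep$ be small enough, depending on $n$.

\emph{(a)} If $n\geq2$, the form $\fh_0$ has trivial kernel on $\cV_n$.

\emph{(b)} Let $n\in\{0,1\}$, $v\in\cV_n$ and $\beta\in\C$. If $\fh_0(v,\cdot)=-\beta(Be,\cdot)$ on $\cV_n$ and $(v+\beta Be,Be)=0$, then $\beta=0$ and $v\in\C\,e\cdot\na u$.
\end{lemma}

\begin{proof}
Let $\xi$ be the curl of a compactly supported smooth field of mode $n$, and let $S_\xi$ be the symmetric part of $\na\xi$. Define
$$v_\xi=u\cdot\na\xi-\xi\cdot\na u-cB\p_3\xi=\cK\xi+\cP(2S_\xi u)-cB\p_3\xi .$$
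On $K$ we have $v_\xi=\cL\xi$, so $v_\xi\in\cV_n$. The computation leading to \eqref{tn} and \eqref{tm} is valid with $z=0$ and $\zeta=\xi$. It gives
\begin{equation}\label{vxi}
\fh_0(v_\xi,w)=(v_\xi-\cK\xi,w)=(2S_\xi u-cB\p_3\xi,w)=O(\sqrt\ell)\|w\| .
\end{equation}
For the same reason, $e\cdot\na u$ is in the kernel of $\fh_0$ when $n\leq1$. By \eqref{concentration}, we also have
\begin{equation}\label{pairing}
(B\xi',v_\xi)=\int\xi'\cdot(\bar\xi\times\omega)\dd x+o(1)\to\Gamma\oint_{\mathcal C}\xi'\cdot(\bar\xi\times e_\phi) .
\end{equation}
We shall use two fields, which near $\mathcal C$ are given by
$$\xi_1=he_3-x_3\na h,\quad h=r^ne^{\ii n\phi};\qquad\xi_2=e^{\ii n\phi}\Big(\frac{g(r)}re_r+\frac\ii ng'(r)e_\phi\Big),$$
where $g(1)=g'(1)=1$ and $g''(1)=1-n^2$. They are divergence free. For $n\geq1$ they have the potentials $(\ii n)^{-1}\xi_i\times\p_\phi$, which we cut off.

(a) Both $S_{\xi_1}$ and $S_{\xi_2}$ vanish on $\mathcal C$. So $S_\xi u$ is bounded for $\xi\in\{\xi_1,\xi_2\}$, and an integration by parts gives
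$$(2S_\xi u,v_{\xi'})=-(2S_\xi u,\xi'\cdot\na u)+O(1)=\int(\bar\xi'\cdot\na S_\xi):u\otimes u\dd x+O(1).$$
Since $S_\xi$ is trace free, \eqref{concentration}, \eqref{vxi} and \eqref{pairing} yield
$$\ell^{-1}\fh_0(v_\xi,v_{\xi'})\to-\frac{\Gamma^2}{4\pi}\oint_{\mathcal C}\Big(\bar\xi'\cdot\na(S_\xi)_{\phi\phi}+\p_3\xi\cdot(\bar\xi'\times e_\phi)\Big).$$
We have $(S_{\xi_1})_{\phi\phi}=x_3\p_r^2h$ and $(S_{\xi_2})_{\phi\phi}=-(g/r)'e^{\ii n\phi}$. The integrand equals $n(n-1)+n=n^2$ for $\xi=\xi'=\xi_1$, equals $n^2-1$ for $\xi=\xi'=\xi_2$, and vanishes for the mixed pairs. Hence $\fh_0$ is negative definite on the plane spanned by $v_{\xi_1},v_{\xi_2}$. If it had a nonzero kernel element, it would be nonpositive on a space of dimension three. Such a space contains a nonzero $v$ with $l_{\xi_1}(v)=l_{\xi_2}(v)=0$, which contradicts Lemma \ref{coercive}.

(b) Take $\xi=\xi_1$ if $n=1$. If $n=0$, take $\xi=e_r/r=\curl(-x_3\na\phi)$ near $\mathcal C$. By \eqref{concentration} and \eqref{pairing}, both $(Be,v_\xi)$ and $(e\cdot\na u,B\xi)$ have nonzero limits. Moreover $(e\cdot\na u,Be)=-\int(e\times\omega)\cdot\bar e\dd x=0$. Subtracting a multiple of $e\cdot\na u$ from $v$, we may thus assume that $l_\xi(v)=0$. Testing the equation with $v_\xi$ and using \eqref{vxi}, we find $|\beta|\lesssim\sqrt\ell\,\|v\|$. Therefore
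$$\fh_0(v,v)=\|\beta Be\|^2=o(\|v\|^2),\qquad|l_e(v)|=\ep^{-1}|\beta|\,\|Be\|^2=o(\|v\|).$$
Lemma \ref{coercive}, applied with $e$ and $\xi$, gives $v=0$, and then $\beta=0$.
\end{proof}

\noindent\textbf{Continuation in the thickness.}
The next lemma removes the dependence of the range of $\ep$ on $n$.

\begin{lemma}\label{generic}
For almost every $\ep\in(0,\ep_0)$, the number $q|_{I=0}$ is irrational and $\fh_0$ has trivial kernel on $\cV_n$ for all $n\geq2$.
\end{lemma}

\begin{proof}
On the support of $\lambda'$, we use as coordinates $\psi\in[0,1]$, $\phi$, and the angle $\alpha$ of the point $Y^{-1}(y)$. Along the streamlines,
$$\frac{\mathrm d\phi}{\mathrm d\alpha}=\tilde q(\psi,\alpha)=\ep F(\psi)\frac{\rho\det\na Y}{|\Psi'|(1+\ep Y_1)},\qquad\Psi(\rho)=\psi,$$
and $q$ is the mean of $\tilde q$ in $\alpha$. By Lemma \ref{ring}(b), $q=\ep F(\psi)Q(\psi,\ep,\ep\ell)$, where $Q$ is positive and analytic in its last two arguments. So, after decreasing $\ep_0$ independently of $n$,
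\begin{equation}\label{mono}
\frac{\mathrm d}{\mathrm d\ep}(\ep Q)=Q+O(\ep\ell)>0 .
\end{equation}
The same argument shows that $q|_{I=0}=\ep F(2)(\det\na^2_y\psi(0))^{-1/2}$ is strictly increasing in $\ep$. It is thus rational for only countably many $\ep$.

Fix $n\geq2$ and $\ep_1\in(0,\ep_0)$. By \eqref{tn},
\begin{equation}\label{h0}
\fh_0(v,w)=(v,w)-\frac\ii n\int\lambda\,(v\times\bar w)\cdot\p_\phi\dd x+\frac1{n\ep}\sum_m\int_0^1\frac{F''(\psi)\,v^I_m\bar w^I_m}{m+nq+\ii0}\dd\psi .
\end{equation}
For $\ep$ near $\ep_1$, the maps $y\mapsto(1+\ep Y_1,\ep Y_2)$ identify neighbourhoods of the cores. With a fixed cut-off, we extend this identification to an axisymmetric diffeomorphism of $\R^3$, analytic in $\ep$ and equal to the identity outside a compact set. We pull back $v$ and $w$ as two-forms; this preserves $\cH_n$. The first two terms of \eqref{h0} then become bounded forms, holomorphic in $\ep$ near $\ep_1$.

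To treat the last term, write the flux of $v$ through a level torus as $\mathsf v(\psi,\alpha)e^{\ii n\phi}\dd\alpha\dd\phi$. After the pull-back, $\mathsf v$ does not depend on $\ep$. Put $\Theta=\int_0^\alpha(\tilde q-q)\dd\alpha$ and
$$\mathsf v_m=\int\mathsf v\,e^{\ii n\Theta-\ii m\alpha}\dd\alpha,\qquad\mathsf w^*_m=\int\bar{\mathsf w}\,e^{-\ii n\Theta+\ii m\alpha}\dd\alpha .$$
In \eqref{h0} we may replace $v^I_m\bar w^I_m$ by $\mathsf v_m\mathsf w_m^*$. Indeed, the streamlines are straight in both systems of angles $(\theta_1,\theta_2)$ and $(\alpha,\phi-\Theta)$. So on a torus where $nq\notin\mathbb Z$, both sums over $m$ equal $\ii$ times the flux of $\vartheta\bar w$, where $\vartheta$ is the solution of mode $n$ of $U\cdot\na\vartheta=-v\cdot\na\psi$. The two sums therefore have the same principal values and the same residues.

Both $\mathsf v_0$ and $v_0^I$ differ from $\int\mathsf v\dd\alpha$ by $O(F(\psi))\|\mathsf v\|_{L^2(\mathrm d\alpha)}$. Hence $\cV_n$ becomes a fixed space, on which the term $m=0$ is bounded and holomorphic in $\ep$. By Parseval's identity, so is the sum of the terms with $m>0$ or $m<-n$. For $-n\leq m<0$, the same is true of the part of the integral near $\psi=0$, which we remove by a cut-off.

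In what remains, $\mathsf v_m$ and $\mathsf w_m^*$ are bounded in $H^1(\mathrm d\psi)$, because $v,w$ are divergence free. Also $\p_\psi q\neq0$ and $F''(1)=0$. We integrate by parts, using
$$\frac1{m+nq+\ii0}=\frac{\p_\psi\log(m+nq+\ii0)}{n\,\p_\psi q}.$$
By \eqref{mono}, $\operatorname{Im}q>0$ when $\operatorname{Im}\ep>0$ and $\ep$ is close to $\ep_1$. Also $\p_\psi\operatorname{Re}q$ is bounded below on the interval considered. So $\log(m+nq+\ii0)$, as an element of $L^2(\mathrm d\psi)$, is holomorphic in a small upper half-disc centred at $\ep_1$ and continuous on its closure. The same is therefore true of $\fh_0$, as a bounded form on $\cV_n$.

By Lemma \ref{lap}(b), $\fh_0$ is Fredholm of index zero at $\ep_1$. On a smaller half-disc, the Lyapunov--Schmidt reduction gives a scalar determinant, holomorphic inside and continuous on the closure, which vanishes exactly where $\fh_0$ has a kernel. By the boundary uniqueness theorem of F.\ and M.\ Riesz, either it vanishes identically, or its real zeros form a null set. The set of $\ep_1$ for which the first alternative holds is open and closed in $(0,\ep_0)$. By Lemma \ref{thin}(a) it is not the whole interval, so it is empty. We conclude by taking the union over $n$ of the exceptional null sets.
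\end{proof}

\noindent\textbf{Conclusion for Theorem \ref{resolvent}.}
Fix $\ep$ as in Lemma \ref{generic}, so small that Lemma \ref{thin}(b) holds and $n_0q\leq1/2$.

\emph{Step 1. Estimates for $\fh_z$.} Let $z\in\bS$ be small and $v,g\in\cH_n$. We claim that, uniformly in $n\geq2$,
\begin{equation}\label{ap2}
\fh_z(v,\cdot)=(g,\cdot)\quad\Longrightarrow\quad\|v\|\lesssim\|g\| .
\end{equation}
For $n\leq1$, we put $v'=v-g+\beta Be$ and claim that
\begin{equation}\label{ap1}
\fh_z(v,\cdot)=(g-\beta Be,\cdot),\quad v'\perp e\cdot\na u\quad\Longrightarrow\quad\|v\|+|\beta|\lesssim\|g\|+|(v',Be)| .
\end{equation}
For large $n$, use \eqref{sectorial} and Lemma \ref{lap}(a). For fixed $n$, suppose that the claim fails along a sequence $z\to0$. Normalize $\|v\|_z+|\beta|=1$, with $\beta=0$ if $n\geq2$; the right-hand sides then tend to $0$. Pass to a weak limit in $\cH_n\times\C$. The functions $v_0^I$ converge pointwise, so the limit of $v$ lies in $\cV_n$ by Fatou's lemma. Since $|W_z|\lesssim W_0$, Lemma \ref{lap}(c) allows us to pass to the limit in $\fh_z(v,w)$ for each $w\in\cV_n$. By Lemma \ref{generic} or Lemma \ref{thin}(b), the limit of $(v,\beta)$ is zero. Then $\fk_z(v,v)\to0$ by Lemma \ref{lap}(b,c), and \eqref{sectorial} contradicts the normalization.

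\emph{Step 2. Estimates in $L^2$ for small $z$.} Let $(z+A)\tilde\zeta=f$, with $\tilde\zeta,f\in H^0_{\dv}$. Define $p\in\C^3$ by requiring that $\cK(\tilde\zeta-p)$ be orthogonal to $\p_1u,\p_2u,\p_3u$, and put $\zeta=\tilde\zeta-p$. Since $A$ annihilates constants, $(z+A)\zeta+zp=f$. The map $\tilde\zeta\mapsto p$ is bounded and preserves modes, so we may treat each mode separately. We extend fields of $H^0_{\dv}$ to divergence free fields in $L^2(\R^3)$ by solving the exterior Neumann problem.

Let $\Pi(\zeta)=\int\zeta\times\omega\dd x$ be the variation of the impulse. For a real constant vector $e'$, the invariance of $\omega$ and of the volume under the flow of $U$ gives
$$\Pi(\cL\zeta)\cdot e'=-\int(\zeta\times\omega)\cdot\cL e'\dd x=-(\cK\zeta,\cK e')=\Pi(\cK\zeta)\cdot e' .$$
Since $\Pi(p)=0$, it follows that $z\Pi(\zeta)=\Pi(f)$. Note also that $(\cK\zeta,Be)=\Pi(\zeta)\cdot\bar e$.

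If $n\geq2$, then $p=0$. Let $g$ be the extension of $f$, and $v=\cK\zeta+g$. Then $v=(z+\cL)\zeta$ on $K$, and $\fh_z(v,\cdot)=(g,\cdot)$. By \eqref{ap2} and \eqref{zeta},
\begin{equation}\label{good}
\|\cK\zeta\|+|z|^2\|\zeta\|\lesssim\|f\| .
\end{equation}

If $n=0$, write $zp=\beta e$, and apply \eqref{ap1} to $v=\cK\zeta+g-\beta Be$. This gives $\|v\|+|zp|\lesssim|z|^{-1}\|f\|$. In this mode $|\gamma|\gtrsim1$ for $m\neq0$, and $v^I=0$ for $m=0$. So \eqref{zeta} gives $\|\zeta\|\lesssim|z|^{-1}\|v\|\lesssim|z|^{-2}\|f\|$.

If $n=1$, we first remove a rigid rotation. For $\varpi\in\C e$, a direct computation gives
$$A(\varpi\times x)=-c\,\varpi\times e_3,\qquad\Pi(\varpi\times x)=\varpi\times\frac12\int x\times\omega\dd x .$$
The last integral is a nonzero vertical vector. We can therefore write $\tilde\zeta=\zeta'+\varpi\times x+p'$, where $|\varpi|\lesssim|z|^{-1}\|f\|$, $\Pi(\zeta')=0$ and $\cK\zeta'\perp e\cdot\na u$. Then $|p-p'|\lesssim|\varpi|$, and
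$$(z+A)\zeta'=f-z\varpi\times x-\beta e,\qquad\beta e=zp'-c\,\varpi\times e_3 .$$
Apply \eqref{ap1}, with $g$ the extension of $f-z\varpi\times x$. We find that $|\beta|\lesssim\|f\|$ and that $\zeta'$ satisfies \eqref{good}. In particular $|zp|\lesssim|z|^{-1}\|f\|$.

In all three cases we have obtained the estimate in (ii).

\emph{Step 3. Existence.} For $\operatorname{Re}z<0$, write
$$z+A=\big(1-\cK(z+\cL)^{-1}\big)(z+\cL).$$
By \eqref{curl}, $\cK(z+\cL)^{-1}$ maps $H^d_{\dv}$ to $H^{d+1}(\R^3)$. So it is compact on $H^0_{\dv}$, and its norm there is $O(1/|z|)$ for large $z\in\bS$. By the analytic Fredholm theorem, $z+A$ is invertible outside a discrete set of eigenvalues. By Step 2, no small $z\in\bS$ is an eigenvalue. Hence the set $\Sigma$ of eigenvalues in $\bS$ is finite. Away from $\Sigma\cup\{0\}$ we have $\|\tilde\zeta\|\lesssim|z|^{-1}\|f\|$, and (ii) follows. In that region, (iii) follows by induction on $d$ from the same smoothing property.

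\emph{Step 4. Higher regularity for $n\leq n_0$ and small $z$.} Let $v=(z+\cL)\zeta$, with $\dv\zeta=0$. The Fourier projections in $\theta$ are orthogonal for the norm of $H^d(K)$ averaged over the torus action. So it suffices to estimate the multipliers in \eqref{zeta} for each $k$.

If $m\neq0$, then $|\gamma|\gtrsim|m|$, and $1/\gamma$ is bounded in every $C^d$. If $m=0$ and $n\neq0$, then $|\gamma|\gtrsim|z|+F(\psi)$. By \eqref{F}, $\lambda$, $\Omega_2$ and all their derivatives are $O(|z|^{-\delta}|\gamma|)$, for any $\delta>0$. Thus $z/\gamma$, $\lambda/\gamma$ and $\lambda'/\gamma$ are $O(|z|^{-\delta})$ in every $C^d$. If $k=0$, then $\zeta=v/z$ and $\cL\zeta=\zeta\cdot\na\lambda=0$. Inserting $\cL\zeta=v-z\zeta$ in \eqref{curl}, we obtain
$$\|\curl\cK\zeta\|_{H^d}+|z|^2\|\zeta\|_{H^d}\lesssim|z|^{-\delta}\|v\|_{H^d(K)},$$
and $|z|^2$ may be replaced by $|z|$ if $n=0$. We apply this to $\zeta$ if $n\neq1$, and to $\zeta'$ if $n=1$. On $K$, the field $v$ is the sum of $\cK\zeta$ (or $\cK\zeta'$), the source and $-\beta e$. By induction on $d$, the bounds of Step 2 therefore hold in $H^d$, with an arbitrarily small additional power of $1/|z|$. This proves (iii). \qed

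\section{Appendix}

We begin with the straight column. We write $\mathsf F(\rho)=F(\Psi(\rho))$; as before, $F,G$ and their derivatives are evaluated at $\Psi$. The rearrangement in (c) is that of Newcomb \cite{Ne}.

\begin{lemma}\label{column}
\emph{(a)} The function $\iota=-\Psi'/(\rho\mathsf F)$ satisfies $\iota'>0$ on $(0,\rho_0)$, and $\iota''(0)>0$.

\emph{(b)} Let $m\neq0$ and $\varphi',\varphi/\rho\in L^2(\rho\dd\rho)$. Then
$$\int_0^\infty\Big(|\varphi'|^2+\Big(\frac{m^2}{\rho^2}-G'\Big)|\varphi|^2\Big)\rho\dd\rho\geq\int_0^\infty\Big(\Psi'^2\Big|\Big(\frac\varphi{\Psi'}\Big)'\Big|^2+\frac{m^2-1}{\rho^2}|\varphi|^2\Big)\rho\dd\rho .$$

\emph{(c)} Let $\Phi(0)=0$ and $\int_0^{\rho_0}(\rho^{-1}|\Phi'|^2+F''F^{-1}|\Phi|^2)\dd\rho<\infty$. Then
$$\int_0^{\rho_0}\Big(|\Phi'|^2+\Big(\frac{F''\Psi'^2}F-F'^2\Big)|\Phi|^2\Big)\frac{\mathrm d\rho}\rho\geq\int_0^{\rho_0}\frac{|\Phi|^2}{\rho^3}\dd\rho .$$
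\end{lemma}

\begin{proof}
(a) The equation for $\Psi$ gives $\rho\iota'=F'(1+\rho^2\iota^2)-2\iota$, and hence
$$(\rho^3\mathsf F\iota')'=\rho^3\mathsf F\iota\,(1+\rho^2\iota^2)(F'^2-FF'').$$
The right-hand side is nonnegative, and it is asymptotic to a positive multiple of $\rho^3$ at $0$.

(b) The positive function $-\Psi'$ solves the Euler--Lagrange equation of the left-hand side for $m=1$. So equality holds for $\varphi\in C_c^\infty(0,\infty)$. The general case follows by density and Fatou's lemma.

(c) We have $F''\Psi'^2/F-F'^2=(\mathsf F''+\mathsf F'/\rho)/\mathsf F$. With $g=1/\rho+\mathsf F'/\mathsf F$, the integrand on the left equals
$$\frac{|\Phi'-g\Phi|^2}\rho+\frac{|\Phi|^2}{\rho^3}+\Big(\frac{g|\Phi|^2}\rho\Big)' .$$
The boundary term vanishes at $0$, since $\Phi=o(\rho)$. Near $\rho_0$, the function $g^2|\Phi|^2$ is integrable by \eqref{F}, while $|g|$ is not. So $g|\Phi|^2\to0$ along a sequence $\rho\to\rho_0$.
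\end{proof}

\begin{proof}[Proof of Lemma \ref{ring}]
We perturb the column, in the spirit of \cite{Fr}. A field $U$ of the form given in (a) satisfies \eqref{beltrami} if
$$-(\p_r^2-r^{-1}\p_r+\p_3^2)\psi=\ep^{-2}G(\psi).$$
We impose this for $y\in D$, and take the right-hand side and the swirl to be zero elsewhere. Then $U\times\curl U=0$, so $U$ is a steady flow. With the condition $U\to-ce_3$ at infinity, the equation becomes
\begin{equation}\label{green}
\psi+\frac c2r^2+\mathrm{const}=\frac1{2\pi}\int_D\sqrt{\frac r{r'}}\,\mathcal G\Big(\frac{\ep^2|y-y'|^2}{rr'}\Big)G(\psi(y'))\dd y' .
\end{equation}
Here $r'=1+\ep y_1'$ and
$$\mathcal G(\tau)=\int_0^\pi\frac{\cos\phi\dd\phi}{\sqrt{\tau+2-2\cos\phi}}=-\frac12A_1(\tau)\log\tau+A_2(\tau).$$
By the classical expansion of the complete elliptic integrals, $A_1,A_2$ are analytic near $0$ and $A_1(0)=1$. Up to a constant, the kernel in \eqref{green} is therefore
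$$\mathsf N(y,y')=-(1+\ep a_1)\log|y-y'|+\mu a_1+\ep a_2,\qquad\mu=\ep\ell,$$
where $a_1,a_2$ are analytic in $(\ep,y,y')$, and $a_1=(y_1-y_1')/2$ at $\ep=0$. We treat $\mu$ as an independent parameter.

Let $\chi$ be a radial cut-off, equal to one near $0$ and supported in $\{\Psi>3/2\}$. Let $\varphi\in C^5(D)$ be small and even in $y_2$, with $\varphi(0)=\p_1\varphi(0)=0$. We define $Y$ and $\psi$ by
$$Y=y-(1-\chi)\varphi\frac{\na\Psi}{|\na\Psi|^2},\qquad\psi\circ Y=\Psi+\chi\varphi .$$
With $\hat c=\ep c$ and a constant $\kappa$, equation \eqref{green} reads
\begin{equation}\label{ift}
\Psi+\chi\varphi+\kappa+\hat c\Big(Y_1+\frac\ep2Y_1^2\Big)=\frac1{2\pi}\int_D\mathsf N(Y(y),Y(y'))\,\varrho(y')\dd y',
\end{equation}
where $\varrho=G(\Psi+\chi\varphi)\det\na Y$. Since $G$ is affine on $[1,\infty)$, the density $\varrho$ is a polynomial function of $\varphi$ with values in $C^4$. It is supported in the interior of $D$.

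Both sides of \eqref{ift} are analytic in $(\varphi,\kappa,\hat c,\ep,\mu)$ with values in $C^5(D)$. Only the logarithm needs checking. For complex $Y$ close to the identity, the ratio of $\sum_i(Y_i(y)-Y_i(y'))^2$ to $|y-y'|^2$ is close to one. One derivative in $y$ produces a kernel of size $|y-y'|^{-1}$. We then substitute $y'=y-h$ and differentiate four more times. The kernel remains $O(1/|h|)$, because $\na^4Y$ is Lipschitz. So the right-hand side is bounded in $C^5$ and pointwise holomorphic, hence holomorphic.

For $\ep=0$, equation \eqref{ift} has the solution $\varphi=0$, $\hat c=\mu\Gamma/4\pi$, with a suitable $\kappa$. The first variation of $\psi$ is $\varphi$, so the linearization at $\ep=\mu=0$ is
$$(\varphi,\kappa,\hat c)\mapsto\varphi+\kappa+\hat cy_1+\frac1{2\pi}\log|\cdot|*(G'(\Psi)\varphi).$$
This map is Fredholm of index zero. An element of its kernel extends to a solution of $\Delta\varphi+G'(\Psi)\varphi=0$ in $\R^2$. Its angular frequencies $0$ and $\pm1$ vanish, by the conditions at the origin and uniqueness for the radial equation. The other frequencies decay at infinity, and vanish by Lemma \ref{column}(b). So $\varphi=0$, and then $\kappa=\hat c=0$.

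The analytic implicit function theorem now gives a solution with $\varphi=O(\ep)$ and $\hat c=\mu\Gamma/4\pi+O(\ep)$. This proves (b) and the formula for $c$. Elliptic regularity gives the smoothness of $\psi$ and its convergence in $C^\infty$. Outside $D$ we define $\psi$ by \eqref{green}. Then $u$ is the Biot--Savart field of
$$\omega=\ep^{-2}G(\psi)\na\phi+\curl(\ep^{-1}F(\psi)\na\phi)\qquad(y\in D).$$
This gives the first limit in \eqref{concentration} and the bound on $|u|$. Let $\mathsf d$ be the distance to $\mathcal C$. Differentiating \eqref{green}, we find, for $C\ep\leq\mathsf d\leq1/2$,
$$u=\frac\Gamma{2\pi\mathsf d}\,e_\phi\times\na\mathsf d+O(\ep\mathsf d^{-2}+|\log\mathsf d|).$$
This gives the second limit in \eqref{concentration}.

It remains to prove (c). The only critical point of $\psi$ in $K$ is the nondegenerate maximum $y=0$. The meridional motion on each level curve is periodic, with period
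$$\frac{2\pi}{\Omega_1}=\ep^2\oint\frac{r\,|\mathrm dy|}{|\na_y\psi|}.$$
During one period $\phi$ increases by $2\pi q$, with $q$ as in \eqref{q}. By the Morse lemma, both line integrals are smooth functions of $\psi\in[0,2]$, and they converge smoothly as $\ep\to0$. Put $\Omega_2=q\Omega_1$. The fields $(U-\Omega_2\p_\phi)/\Omega_1$ and $\p_\phi$ are smooth on $K$. They commute, their flows are $2\pi$-periodic, and the first one vanishes on $\mathcal C$. Let $\theta_1,\theta_2$ be their flow times from the segment $\{\phi=0,\ y_2=0,\ y_1>0\}$, and let $I=\int_\psi^2\mathrm d\psi/\Omega_1$. The identity $(\na\psi\times\na\phi)\cdot\na\theta_1=\Omega_1$ gives the volume form.

In the variable $y$, the meridional part of $\p_{\theta_1}$ converges smoothly to $\p_\alpha$. The function $\p_{\theta_1}\phi$ is smooth, contains the factor $F(\psi)$, vanishes at $y=0$, and is $O(\ep^2)$ in $C^1$. This gives the statements on the coordinates. Finally, $\p_\psi\log q$ differs by $o(1)$, uniformly, from its value $\iota'/(\iota|\Psi'|)$ for the column. The latter is positive up to $\rho=0$ by Lemma \ref{column}(a), and it tends to $+\infty$ at $\rho_0$. This proves the last inequality in \eqref{q}.
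\end{proof}

\begin{proof}[Proof of Lemma \ref{structure}]
(a) On $K_j$ we set $\mathcal B(\eta)=\bu_j\circ X$. Its invariances are clear from the integral formula. Extend $\eta|_{K_j}$ by a bounded linear operator to a compactly supported field in $H^d(\R^3)$. Then $X$ becomes a diffeomorphism of $\R^3$. With $\na_X=(\na X)^{-T}\na$, the pair $(V,\pi)=(\bu_j\circ X,0)$ solves
$$\na_X\times V+\na_X\pi=J^{-1}\omega\cdot\na X,\qquad\na_X\cdot V=0 .$$
For $\eta=0$, the left-hand side is an isomorphism from $\{(V,\pi)\in L^6:\na(V,\pi)\in H^{d-1}\}$ onto $(H^{d-1})^4$. Since $H^{d-1}$ is an algebra, a Neumann series shows that $\mathcal B$ is analytic.

For $l\neq j$ and $x'\in K_j$, we have
$$\bu_l(X(x'))=\frac1{4\pi t^2}\int_{K_l}(\omega\cdot\na X)\times\mathsf k\Big(c_j-c_l+\frac{\mathsf x(x')-\mathsf x(x)}t\Big)\dd x,$$
where $\mathsf k(x)=x/|x|^3$, and $\mathsf x=x+x_i+\eta$ on $K_i$. We expand $\mathsf k$ in a power series at $c_j-c_l\neq0$. Since $\int_{K_l}\omega\cdot\na X\dd x=0$, the monomials which do not contain $\mathsf x(x)$ give no contribution. This yields the factor $t^{-3}$ and the form of $\mathcal M$.

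(b) For a test field $\Xi$, an integration by parts shows that the variation of $\int_{K_l}(\omega\cdot\na X)\cdot\Xi(X)\dd x$ is
$$\int_{K_l}\big(\delta X\times(\omega\cdot\na X)\big)\cdot(\curl\Xi)(X)\dd x .$$
So for $\delta X=\zeta\cdot\na X$, the variation of $\bu_l$ is
$$\mathbf v_l=\cP\big[((\na X)^{-T}(\zeta\times\omega_l))\circ X^{-1}\big].$$
Using the extension of $X|_{K_j}$, put $w=J(\na X)^{-1}\mathbf v_j\circ X$ and $\mathsf G=J^{-1}(\na X)^T\na X$. Then $w$ is divergence free, and $\mathsf Gw$ differs from $\zeta\times\omega_j$ by a gradient. Hence $w=(\cP\mathsf G\cP)^{-1}\cK\zeta$, the inverse being taken on divergence free fields. Next,
$$(\p_t+U\cdot\na)(\zeta\cdot\na X)=\na X\,(\p_t+\cL)\zeta+\zeta\cdot\na(\p_t+U\cdot\na)X .$$
Combining these formulas, we obtain \eqref{linearization} on $K_j$, with
$$\Lambda^1=1-(\cP\mathsf G\cP)^{-1},\qquad\Lambda^2=J(\na X)^{-1}-1,$$
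$$t^{-3}\Lambda^3(\zeta,p)=-J(\na X)^{-1}\sum_{l\neq j}\big(\mathbf v_l+(p_j-p_l)\cdot\na\bu_l\big)\circ X .$$
These operators take divergence free values, by Piola's identity. The first two are analytic in $\eta$, because $H^{d-1}\subset W^{d',\infty}$. Away from the origin, the kernels of $\cP$ and of the gradient of the Biot--Savart operator are analytic and homogeneous of degree $-3$. Expanding them at $c_j-c_l$, as in (a), gives the claim for $\Lambda^3$.
\end{proof}

\end{document}
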